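\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\MM}{\mathcal{M}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Scattering for non-elliptic NLS]{On large data scattering for mass-critical non-elliptic Schr\"odinger equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the mass-critical nonlinear Schr\"odinger equation in dimensions $d\ge3$, with the Laplacian replaced by a second order operator of indefinite signature. We prove global well-posedness and scattering for all $L^2$ data, of any size, which are invariant under the rotations of one plane in which the equation is defocusing. No assumption is made in the other $d-2$ variables. In particular, in signature $(k,l)$ with $k,l\ge2$, all bi-radial solutions scatter for either sign of the nonlinearity. The energy of these equations is not coercive, and the proof does not use it.
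\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and motivations}
Consider the mass-critical nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{eq:general}
iu_t+\Delta_{z'}u-\Delta_{z''}u=\pm|u|^{\frac4d}u,\qquad (z',z'')\in\R^k\times\R^l,\quad d=k+l.
\end{equation}
It is called non-elliptic, or hyperbolic, when $k,l\ge1$. Dispersion of mixed sign occurs for deep water waves and in optics, see \cite{SS}.

The elliptic defocusing case is well understood. For $d\ge3$, Tao, Visan and Zhang \cite{TVZ} proved that radial $L^2$ solutions are global and scatter, and Dodson \cite{D} removed the symmetry. See also \cite{W} for a recent treatment of the planar case.

In the non-elliptic case the dispersive and Strichartz estimates are unchanged. Hence so are the local theory and the small data theory, see Ghidaglia and Saut \cite{GS1}. The same authors showed that there are no localized travelling waves \cite{GS2}. One may therefore expect all solutions of \eqref{eq:general} to scatter, but even global existence for large data is a long-standing open problem. We refer to the survey \cite{SW}. The closest earlier work is that of Dodson, Marzuola, Pausader and Spirn \cite{DMPS}, who established a profile decomposition for the planar equation. For the related defocusing Davey--Stewartson II equation, large data scattering was proved in \cite{NRT} by complete integrability.

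There are two obstacles to the elliptic methods. First, the conserved energy
\[
\int \tfrac12|\nabla_{z'}u|^2-\tfrac12|\nabla_{z''}u|^2\pm\tfrac{d}{2(d+2)}|u|^{2+\frac4d}
\]
controls no norm. In the elliptic theory it is the energy that excludes self-similar blow-up and frequency cascades. Second, the symmetry group contains the hyperbolic rotations, which form a non-compact family and preserve no isotropic frequency scale.

In this paper we settle the problem for $d\ge3$ under a rotational symmetry. This gives the non-elliptic counterpart of \cite{TVZ}, with a much weaker symmetry assumption. As far as we know, it is the first result for a non-elliptic equation \eqref{eq:general} which gives global existence for all $L^2$ data in a symmetry class.

\subsection{Notations}
From now on $d\ge3$ and $z=(x,y)\in\R^2\times\R^{d-2}$. We fix arbitrary signs $\epsilon_m\in\{\pm1\}$ and set
\[
L=\Delta_x+\sum_{m=1}^{d-2}\epsilon_m\partial_{y_m}^2,\qquad F(u)=|u|^{\frac4d}u .
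\]
A function is \emph{axisymmetric} if it depends on $x$ only through $|x|$. We put $q=\frac{2(d+2)}d$, $2^*=\frac{2d}{d-2}$ and $2_*=\frac{2d}{d+2}$. For a time interval $I$ we write $L^q(I)=L^q(I\times\R^d)$ and
\[
E(I)=L^2_tL^{2^*}_z,\qquad E'(I)=L^2_tL^{2_*}_z,\qquad S(I)=E(I)\cap L^\infty_tL^2_z .
\]
By H\"older's inequality,
\begin{equation}\label{eq:holder}
\iint|f|^{\frac4d}|g|^2\,dz\,dt\le\|f\|_{L^\infty_tL^2_z}^{\frac4d}\|g\|_E^2 .
\end{equation}

All Littlewood--Paley projections act \emph{in the variable $x$ only}. The dual variable of $x$ is $\xi$, and $\lambda,\mu$ denote dyadic numbers. We write $u_{\le\lambda}=P_{\le\lambda}u=\varphi_\lambda*_xu$, where $\varphi_\lambda=\lambda^2\varphi(\lambda\,\cdot)$. The symbol of $P_{\le1}$ is smooth and radial, takes values in $[0,1]$, equals $1$ for $|\xi|\le1$ and vanishes for $|\xi|\ge2$. Also $u_{>\lambda}=u-u_{\le\lambda}$ and $u_\lambda=u_{\le\lambda}-u_{\le\lambda/2}$. The symbols $\lesssim$ and $\sim$ have their usual meaning.

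\subsection{The statement of main results}
We consider the Cauchy problem
\begin{equation}\label{eq:nls}
iu_t+Lu=|u|^{\frac4d}u,\qquad u(0)=u_0 .
\end{equation}

\begin{thm}\label{thm:main}
Let $d\ge3$, and let $u_0\in L^2(\R^d)$ be axisymmetric. Then the solution of \eqref{eq:nls} is global and
\begin{equation}\label{eq:bound}
\|u\|_{L^q(\R)}\le C(\|u_0\|_{2}),
\end{equation}
with a finite nondecreasing function $C$. Moreover, there exist $u^\pm\in L^2$ such that $\|u(t)-e^{itL}u^\pm\|_2\to0$ as $t\to\pm\infty$.
\end{thm}

For example, the theorem applies to all axisymmetric $L^2$ solutions of
\[
iu_t+(\partial_1^2+\partial_2^2-\partial_3^2)u=|u|^{\frac43}u .
\]
When both blocks in \eqref{eq:general} have dimension at least two, the sign of the nonlinearity plays no role.

\begin{cor}\label{cor:biradial}
Let $k,l\ge2$, and let $u_0=u_0(|z'|,|z''|)\in L^2(\R^d)$. For either sign, the solution of \eqref{eq:general} is global, obeys \eqref{eq:bound} and scatters.
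\end{cor}

We also recover the Sobolev bound which the energy fails to provide.

\begin{cor}\label{cor:open}
There is an open subset of $L^2(\R^d)$, containing all axisymmetric functions, on which the solutions of \eqref{eq:nls} are global and scatter. If $u_0\in H^1$ is axisymmetric, then
\[
\sup_{t\in\R}\|\nabla u(t)\|_2\le C(\|u_0\|_2)\|\nabla u_0\|_2 .
\]
\end{cor}

\begin{rem}
We do not treat general data, the planar cubic equation, or the focusing sign in signature $(d-1,1)$. Our proof is by contradiction and gives no explicit form for the function $C$.
\end{rem}

\subsection{A technical remark}
The scheme is a familiar one. We use the induction method of Bourgain \cite{B}, with frequency localization as in \cite{CKSTT}. We then prove a long-time Strichartz estimate in the sense of Dodson \cite{D}, and a truncated Morawetz estimate. As in \cite{TVZ}, the symmetry enters through weighted Strichartz estimates.

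The main point is that each step can be carried out in the plane of symmetry alone. The variable $y$ only supplies the factor $|t|^{-(d-2)/2}$ in the dispersive estimate. We never prove compactness in $y$ and never extract a minimal solution. In particular, no profile decomposition is needed.

The second point is the replacement for the energy. Let $\rho(t,s)$ be the marginal of $|u|^2$ in the variable $s=x_1$. The equation is defocusing in this direction, and formally
\[
D(t)=\iint|s-s'|\,\rho(t,s)\rho(t,s')\,ds\,ds'
\]
is convex in $t$, whatever the signs $\epsilon_m$. This is the one-directional interaction Morawetz identity of Planchon and Vega \cite{PV}; see also \cite{CGT}. If the $x$-frequency of the solution tends to zero as $t$ increases, then $D'\to0$, so $D$ is nonincreasing. On the other hand, the uncertainty principle forces the mass to spread out. Section \ref{sec:rigid} proves a truncated version of this contradiction which applies to $L^2$ solutions.

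\subsection{Structure of the paper}
Section \ref{sec:pre} contains the linear estimates. Theorem \ref{thm:main} is proved in Sections \ref{sec:loc} and \ref{sec:rigid}, and the corollaries in Section \ref{sec:cor}. Section \ref{sec:further} comments on the cases left open.

\section{Preliminaries}\label{sec:pre}

The kernel of $e^{itL}$ has modulus $(4\pi|t|)^{-d/2}$. A pair $(a,r)$ is admissible if $2\le a\le\infty$ and $\frac2a+\frac dr=\frac d2$. The pairs $(q,q)$, $(2,2^*)$ and $(\infty,2)$ are admissible.

\begin{lem}[Keel--Tao \cite{KT}]\label{lem:kt}
Let $H$ be a Hilbert space and let $U(t):H\to L^2(\R^d)$ satisfy
\[
\|U(t)\|_{H\to L^2}\lesssim1,\qquad \|U(t)U(s)^*\|_{L^1\to L^\infty}\lesssim\delta\,|t-s|^{-\frac d2}.
\]
Then for all admissible pairs $(a,r)$ and $(\tilde a,\tilde r)$,
\begin{gather*}
\|U(t)f\|_{L^a_tL^r_z}\lesssim\delta^{\frac12-\frac1r}\|f\|_H,\\
\Big\|\int_{t_0}^tU(t)U(s)^*G(s)\,ds\Big\|_{L^a_tL^r_z}\lesssim\delta^{1-\frac1r-\frac1{\tilde r}}\|G\|_{L^{\tilde a'}_tL^{\tilde r'}_z}.
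\end{gather*}
\end{lem}

The case $\delta=1$ is \cite[Theorem 1.2]{KT}. The general case follows by the substitution $t=\delta^{2/d}t'$. Taking $U(t)=e^{itL}$ gives the usual Strichartz estimates.

The next lemma is the standard $L^2$ theory, see \cite{CW,GS1}. Its proof uses only the Strichartz estimates, the self-adjointness of $L$, and the inequality
\begin{equation}\label{eq:lip}
|F(a)-F(b)|\lesssim(|a|+|b|)^{\frac4d}|a-b| .
\end{equation}

\begin{lem}\label{lem:local}
For every datum in $L^2$, \eqref{eq:nls} has a unique maximal solution, which lies in $C(I;L^2)\cap L^q(I)$ for each compact subinterval $I$ of its lifespan. It conserves the mass $\|u(t)\|_2^2$, preserves axisymmetry, and has the following properties.
\begin{enumerate}
\item $\|u\|_{S(I)}\lesssim\|u_0\|_2+\|u\|_{L^q(I)}^{q-1}$. For small data, $\|u\|_{L^q(\R)}\lesssim\|u_0\|_2$.
\item If the $L^q$ norm on the lifespan is finite, then $u$ is global and scatters.
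\item Let $t_0\in I$, and let $\tilde u\in C(I;L^2)$ solve $i\tilde u_t+L\tilde u=F(\tilde u)+e$ with $\|\tilde u\|_{L^q(I)}\le\Lambda$. If $\|e\|_{L^{q'}(I)}+\|u(t_0)-\tilde u(t_0)\|_2$ is small enough in terms of $\Lambda$, then $u$ exists on $I$ and $\|u-\tilde u\|_{L^q(I)}\le1$.
\end{enumerate}
\end{lem}

We turn to the effect of the symmetry. Improved Strichartz estimates for radial data are well known, see \cite{Sh,GW}. The form we need is that the constant in the dispersive estimate is small away from the axis. Let $\Pi$ be the orthogonal projection onto functions which are radial in $x$.

\begin{lem}\label{lem:kernel}
Let $P=P_\lambda$ or $P=P_{>\lambda}$. The kernel $K_t$ of $e^{it\Delta_x}P^2\Pi$ on $\R^2$ satisfies
\[
|K_t(x,x')|\lesssim|t|^{-1}\big\langle\lambda\min(|x|,|x'|)\big\rangle^{-\frac12}.
\]
\end{lem}

\begin{proof}
By scaling take $\lambda=1$, and put $r=|x|$, $r'=|x'|$. Since $P^2\Pi$ is bounded on $L^1$, we have $|K_t|\lesssim|t|^{-1}$. So we may assume $r,r'\ge1$.

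For $m\in C_c^\infty(0,\infty)$, the kernel of $e^{it\Delta_x}m(|D_x|)\Pi$ is
\[
\frac1{2\pi}\int_0^\infty e^{-it\varrho^2}m(\varrho)J_0(r\varrho)J_0(r'\varrho)\,\varrho\,d\varrho .
\]
For $s\gtrsim1$ one has $J_0(s)=\sum_\pm e^{\pm is}b_\pm(s)$ with $|b_\pm^{(j)}(s)|\lesssim s^{-\frac12-j}$. The resulting phases are $-t\varrho^2+(\pm r\pm r')\varrho$.

If $|t|\gg r+r'$, one integration by parts gives the bound $(rr')^{-1/2}|t|^{-1}$. If $|t|\lesssim r+r'$, van der Corput's lemma gives
\[
(rr')^{-\frac12}|t|^{-\frac12}\lesssim\min(r,r')^{-\frac12}|t|^{-1}.
\]
This proves the claim for $P_1$. For $P_{>1}$, decompose the symbol dyadically and sum the rescaled bounds $|t|^{-1}(\mu\min(r,r'))^{-1/2}$ over $\mu\gtrsim1$.
\end{proof}

For $0<\delta<1$ define
\[
w_\lambda(x)=\min\big(1,\delta\langle\lambda x\rangle^{\frac12}\big).
\]
Then $\delta\le w_\mu\le w_\lambda\le1$ for $\mu\le\lambda$. Uniformly in $\delta$, we have $w_{\lambda/4}\sim w_\lambda$ and
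\begin{equation}\label{eq:moderate}
w_\lambda(x+h)\lesssim\langle\lambda h\rangle^{\frac12}w_\lambda(x).
\end{equation}

\begin{lem}\label{lem:endpoint}
For axisymmetric $G$, uniformly in $\delta$ and $\lambda$,
\[
\Big\|w_\lambda\int_{t_0}^te^{i(t-s)L}G_{>\lambda}(s)\,ds\Big\|_E\lesssim\delta^{\frac2d}\|w_\lambda^{-1}G_{>\lambda}\|_{E'} .
\]
\end{lem}

\begin{proof}
Let $H$ be the axisymmetric subspace of $L^2$, and let $U(t)=w_\lambda e^{itL}P_{>\lambda/2}$. We have
\[
w_\lambda(x)w_\lambda(x')\le\delta\big\langle\lambda\min(|x|,|x'|)\big\rangle^{\frac12}.
\]
Lemma \ref{lem:kernel} and the dispersive estimate in $y$ therefore give the hypothesis of Lemma \ref{lem:kt} with constant $\delta$. Apply that lemma to $w_\lambda^{-1}G_{>\lambda}$, and use $P_{>\lambda/2}P_{>\lambda}=P_{>\lambda}$.
\end{proof}

The last lemma of this section locates the spacetime norm of a solution in terms of its value at one time. Fix $\sigma=\frac1{4(d+2)}$.

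\begin{lem}\label{lem:weights}
Let $u$ be an axisymmetric solution on $I\ni t_0$ with $\|u\|_{L^q(I)}\le\Lambda$. For each axisymmetric $f\in L^2$ there is a function $v$ such that, for $\theta=\pm\sigma$,
\begin{align}
\|u-v\|_{L^q(I)}&\lesssim_\Lambda\|u(t_0)-f\|_2,\label{eq:w0}\\
\big\||x|^{\theta}v\big\|_{L^q(I)}&\lesssim_\Lambda\big\||D_x|^{-\theta}f\big\|_2,\label{eq:w1}\\
\Big\|\Big|\frac{x}{t-t_0}\Big|^{\theta}v\Big\|_{L^q(I)}&\lesssim_\Lambda\big\||x|^{-\theta}f\big\|_2.\label{eq:w2}
\end{align}
\end{lem}

\begin{proof}
Take $t_0=0$. We first prove \eqref{eq:w1} and \eqref{eq:w2} with $e^{itL}f$ in place of $v$. For dyadic $R$ and $\mu$ we claim that
\[
\|e^{itL}P_\mu f\|_{L^q(\{|x|\sim R\})}\lesssim\min\Big(\mu R,\frac1{\mu R}\Big)^{2\sigma}\|\hat f\|_{L^2(|\xi|\sim\mu)} .
\]
For $\mu R\le1$, the H\"older and Bernstein inequalities in $x$ gain a factor $(\mu R)^{2/q}$ over the Strichartz estimate. For $\mu R\ge1$, apply Lemmas \ref{lem:kt} and \ref{lem:kernel} to $\mathbf 1_{|x|\sim R}\,e^{itL}P_\mu$ with $\delta=(\mu R)^{-1/2}$, noting that $\frac12-\frac1q=\frac1{d+2}$. This proves the claim. Schur's test and $\ell^2\subset\ell^q$ now give \eqref{eq:w1}.

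The explicit formula for the kernel gives
\[
|e^{itL}f(z)|=c|t|^{-\frac d2}\Big|\big(e^{-\frac{i}{4t}L}\hat f\,\big)\Big(\frac{Jz}{2t}\Big)\Big|,\qquad J=\operatorname{diag}(1,1,\epsilon_1,\dots,\epsilon_{d-2}).
\]
Since $\frac{dq}2=d+2$, the change of variables $(t,z)\mapsto(-\frac1{4t},\frac{Jz}{2t})$ turns \eqref{eq:w2} for $f$ into \eqref{eq:w1} for $\hat f$.

Next let $W$ be one of the weights $1$, $|x|^\theta$, $|x/t|^\theta$. Compose the free estimate for $W$ with the dual of the free estimate for $W^{-1}$. For axisymmetric $G$ this gives
\[
\Big\|W\int_\R e^{i(t-s)L}G(s)\,ds\Big\|_{L^q}\lesssim\|WG\|_{L^{q'}} .
\]
As $q'<q$, the Christ--Kiselev lemma \cite{CK} allows us to replace $\int_\R$ by $\int_0^t$.

Finally put $V=|u|^{4/d}$ and consider the linear equation
\[
v(t)=e^{itL}f-i\int_0^te^{i(t-s)L}(Vv)(s)\,ds .
\]
We have $\|WVv\|_{L^{q'}}\le\|V\|_{L^{(d+2)/2}}\|Wv\|_{L^q}$. Split $I$ into $O_\Lambda(1)$ intervals on which $\|V\|_{L^{(d+2)/2}}$ is small, and solve successively on these intervals, moving away from $0$. The iteration contracts both in $L^q$ and in each weighted norm in which the free term is finite. This gives \eqref{eq:w1} and \eqref{eq:w2}. Since $u$ solves the same linear equation with datum $u(0)$, it also gives \eqref{eq:w0}.
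\end{proof}

\section{Proof of Theorem \ref{thm:main}: localization}\label{sec:loc}

Let $\Lambda(M)$ be the supremum of $\|u\|_{L^q(I)}$ over all axisymmetric solutions of mass at most $M$ on compact intervals $I$. By Lemma \ref{lem:local}, it suffices to prove that $\Lambda$ is finite everywhere. Suppose that it is not. Then
\[
M_c=\sup\{M:\Lambda(M)<\infty\}\in(0,\infty),
\]
and there are axisymmetric solutions $u_n$ on compact intervals $I_n$ with
\begin{equation}\label{eq:sequence}
\|u_n(t)\|_2^2\to M_c,\qquad\|u_n\|_{L^q(I_n)}\to\infty .
\end{equation}
From now on, constants may depend on $M_c$ and on this sequence. They do not depend on $n$, or on the indices and frequencies introduced below.

For $t\in I_n$, let $N_n(t)$ be a median of $|\xi|$ for the density $|\hat u_n(t)|^2$. Let $X_n(t)$ be a median of $|x|$ for the density $|u_n(t)|^2$.

\begin{lem}\label{lem:tight}
For every $\eta>0$ there is $C(\eta)$ such that, for all large $n$ and all $t\in I_n$,
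\[
\|\hat u_n(t)\|_{L^2(|\log(|\xi|/N_n(t))|\ge C(\eta))}+\|u_n(t)\|_{L^2(|\log(|x|/X_n(t))|\ge C(\eta))}\le\eta .
\]
\end{lem}

\begin{proof}
Suppose that the bound for the first term fails. Along a subsequence there are $t_n\in I_n$, $C_n\to\infty$ and $c>0$ such that $\hat u_n(t_n)$ has mass at least $c$ in the region $\log(|\xi|/N_n(t_n))\ge C_n$, or in the region $\log(|\xi|/N_n(t_n))\le-C_n$.

Divide $[0,C_n]$, respectively $[-C_n,0]$, into $\lfloor\sqrt{C_n}\rfloor$ equal parts. One of the corresponding annuli carries mass $o(1)$. Using sharp cutoffs we obtain
\[
u_n(t_n)=f_n+g_n+o_{L^2}(1),
\]
where $\hat f_n$ is supported in $|\xi|\le\alpha_n$, $\hat g_n$ is supported in $|\xi|\ge\beta_n$, and $\alpha_n/\beta_n\to0$.

One piece has at least half of the mass, and the other has mass at least $c$. Hence both masses are at most some fixed $M<M_c$ for large $n$. The solutions $v_n,\tilde v_n$ with data $f_n,g_n$ at time $t_n$ are therefore global and bounded in $L^q$. By Lemma \ref{lem:weights},
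\[
\|v_n\tilde v_n\|_{L^{q/2}}\le\big\||x|^{-\sigma}v_n\big\|_{L^q}\big\||x|^{\sigma}\tilde v_n\big\|_{L^q}\lesssim(\alpha_n/\beta_n)^\sigma\to0 .
\]
Since $|F(a+b)-F(a)-F(b)|\lesssim|ab|^{1/2}(|a|+|b|)^{4/d}$, the sum $v_n+\tilde v_n$ solves the equation up to an error $o(1)$ in $L^{q'}$. By Lemma \ref{lem:local}(3), $\|u_n\|_{L^q(I_n)}$ is bounded. This contradicts \eqref{eq:sequence}.

The second term is treated in the same way. One cuts in $|x|$ instead of $|\xi|$, and uses \eqref{eq:w2} instead of \eqref{eq:w1}.
\end{proof}

We now collect what is needed later. The symbol $o(1)$ denotes a quantity which tends to zero as $n\to\infty$, uniformly in $t$, with all other parameters fixed.

\begin{definition}\label{def:conc}
A \emph{concentrating sequence} consists of axisymmetric solutions $u=u_n$ with masses tending to $M_c$, dyadic numbers $(N_j)_{j\in\Z}$ with $N_0=1$, and consecutive compact intervals $J_j=J_j^n$, defined for $n$ large depending on $j$, such that
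\begin{equation}\label{eq:scales}
\|u\|_{L^q(J_j)}=1,\qquad N_{j+1}\sim N_j,\qquad|J_j|\sim N_j^{-2}.
\end{equation}
We also require a bounded nonincreasing function $\varepsilon$, with $\varepsilon(r)\to0$ as $r\to\infty$, such that for $t\in J_j$ and dyadic $r\ge1$, $\lambda\ge N_j$,
\begin{gather}
\|u_{\le\lambda}(t)\|_{L^2(|x|\ge r/N_j)}\le\varepsilon(r)+o(1),\label{eq:space}\\
\sup_{\mu\le\lambda}\Big(\frac\mu\lambda\Big)^{\frac23}\|u_{>\mu}(t)\|_2+\frac1\lambda\|\nabla_xu_{\le\lambda}(t)\|_2\le\varepsilon\Big(\frac\lambda{N_j}\Big)+o(1).\label{eq:freq}
\end{gather}
\end{definition}

By Lemma \ref{lem:local}(1), $\|u\|_{L^q(J_j)}=1$ implies $\|u\|_{S(J_j)}\lesssim1$.

\begin{prop}\label{prop:conc}
If Theorem \ref{thm:main} fails, then a concentrating sequence exists.
\end{prop}

\begin{proof}
Pass to a subsequence in \eqref{eq:sequence} so that $I_n$ contains consecutive intervals $J_j$, $|j|\le n+1$, with $\|u_n\|_{L^q(J_j)}=1$. We take $n$ large and drop it from the notation. Fix $|j|\le n$ and put $J^*=J_{j-1}\cup J_j\cup J_{j+1}$.

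For $t_0\in J^*$, let $\Gamma(t_0)$ be the set of $(t,x,y)\in J^*\times\R^d$ for which
\[
C_0^{-1}\le N(t_0)|x|\le C_0,\qquad C_0^{-1}\le\frac{X(t_0)|x|}{|t-t_0|}\le C_0 .
\]
We claim that for $C_0$ large,
\begin{equation}\label{eq:gamma}
\iint_{(J^*\times\R^d)\setminus\Gamma(t_0)}|u|^q\le\tfrac14 .
\end{equation}
Indeed, apply Lemma \ref{lem:weights} on $J^*$, with $f$ the restriction of $u(t_0)$ to the frequency annulus of Lemma \ref{lem:tight}. Then
\[
\|u-v\|_{L^q}\lesssim\eta,\qquad\big\|(N(t_0)|x|)^{\pm\sigma}v\big\|_{L^q}\lesssim_\eta1 .
\]
Choosing $\eta$ small and then $C_0$ large disposes of the set where the first condition fails. For the second condition, use the spatial annulus and \eqref{eq:w2}.

By \eqref{eq:gamma}, any two of the sets $\Gamma(t_0)$ intersect. Hence $N(t)$ is comparable on $J^*$ to one dyadic number $N_j$, and $N_{j+1}\sim N_j$. Moreover $\Gamma(t_0)$ meets each of the three time slabs, so
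\begin{equation}\label{eq:times}
\text{each of }J_{j-1},J_j,J_{j+1}\text{ contains a time }t\text{ with }|t-t_0|\sim X(t_0)/N_j .
\end{equation}

Apply \eqref{eq:holder} on $J_j$ with $f=g=u\mathbf 1_{|x|\le C/N_j}$. By \eqref{eq:gamma} we find $t_1\in J_j$ with $\|u(t_1)\|_{L^2(|x|\le C/N_j)}\gtrsim1$. Lemma \ref{lem:tight} then forces $X(t_1)\lesssim N_j^{-1}$. Using \eqref{eq:times} for $J_{j\pm1}$ with $t_0=t_1$, we get $|J_j|\lesssim N_j^{-2}$. Using it for $J_j$, we get
\[
X(t_0)/N_j\lesssim|J_j|\lesssim N_j^{-2}\qquad\text{for all }t_0\in J_j .
\]
Conversely $X(t_0)N_j\gtrsim1$, by Lemma \ref{lem:tight} and Bernstein's inequality
\begin{equation}\label{eq:bernstein}
\|P_{\le\lambda}f\|_{L^2(|x|\le\varrho)}\lesssim\lambda\varrho\|f\|_2 .
\end{equation}
Thus $|J_j|\sim N_j^{-2}$, and $X(t)\sim N_j^{-1}$ on $J_j$.

Rescale so that $N_0=1$. Each $N_j$ then takes only finitely many values as $n$ varies. After a diagonal extraction, it is independent of $n$ for large $n$.

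Now \eqref{eq:space} follows from Lemma \ref{lem:tight} and the rapid decay of $\varphi$. For \eqref{eq:freq}, separate the frequencies below and above $\sqrt{\lambda N_j}$. The former contribute $O((N_j/\lambda)^{1/3})$, and the latter are controlled by Lemma \ref{lem:tight}.
\end{proof}

\section{Proof of Theorem \ref{thm:main}: rigidity}\label{sec:rigid}

We show that there is no concentrating sequence. Suppose that we are given one. For integers $a\le b$ set
\[
I_{a,b}=J_a\cup\dots\cup J_b,\qquad K_{a,b}=\sum_{j=a}^bN_j .
\]
For an interval $I$ set
\[
Z(\lambda;I)=\|u_{>\lambda}\|_{S(I)}+\lambda^{-1}\|\nabla_xu_{\le\lambda}\|_{S(I)} .
\]

\subsection{A long-time Strichartz estimate}

\begin{lem}\label{lem:long}
For $a\le j_0\le b$ and $\lambda\ge N_{j_0}$,
\[
Z(\lambda;I_{a,b})\lesssim\Big(\frac{K_{a,b}}\lambda\Big)^{\frac23}+\varepsilon\Big(\frac\lambda{N_{j_0}}\Big)+o(1).
\]
\end{lem}

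\begin{proof}
All spacetime norms are taken on $I_{a,b}$, and $K=K_{a,b}$. The parameter $\delta$ in $w_\lambda$ will be chosen small. Until then, dependence on $\delta$ is shown explicitly. For every dyadic $\lambda$ put
\begin{gather*}
B(\lambda)=\|w_\lambda u_{>\lambda}\|_E,\qquad B^*(\lambda)=\sup_{\mu\le\lambda}\Big(\frac\mu\lambda\Big)^{\frac23}B(\mu),\\
G(\lambda)=\|w_\lambda^{-1}P_{>\lambda}F(u)\|_{E'} .
\end{gather*}
These quantities are finite. We claim that for large $n$ and all $\lambda$,
\begin{equation}\label{eq:G}
G(\lambda)\lesssim B^*(\lambda)+C_\delta(K/\lambda)^{\frac23}.
\end{equation}

Since $P_{>\lambda}g(x)=\int\varphi_\lambda(h)(g(x)-g(x-h))\,dh$, \eqref{eq:moderate} gives
\[
\|w_\lambda^{-1}P_{>\lambda}g\|_{2_*}\lesssim\min\big(\|w_\lambda^{-1}g\|_{2_*},\ \lambda^{-1}\|w_\lambda^{-1}\nabla_xg\|_{2_*}\big).
\]
Use the first bound for $F(u)-F(u_{\le\lambda})$ and the second for $F(u_{\le\lambda})$. With $V=|u|^{4/d}+|u_{\le\lambda}|^{4/d}$, we obtain at each time
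\begin{equation}\label{eq:split}
\|w_\lambda^{-1}P_{>\lambda}F(u)\|_{2_*}\lesssim\|w_\lambda^{-1}Vu_{>\lambda}\|_{2_*}+\frac1\lambda\sum_{\mu\le\lambda}\|w_\mu^{-1}V\nabla_xu_\mu\|_{2_*}.
\end{equation}

Let $t\in J_j$. We have $w_\mu=1$ for $|x|\ge\delta^{-2}\mu^{-1}$. By \eqref{eq:bernstein} and \eqref{eq:freq}, the $L^2$ norms of $u$ and $u_{\le\lambda}$ on the complementary region are
\[
\lesssim\delta^{-2}rN_j/\mu+\varepsilon(r)+o(1)
\]
for any fixed dyadic $r\ge1$. Here $o(1)$ does not depend on $\mu$ or $\lambda$. Choose $r$, and then $A_\delta$, so large that this is at most $\delta^{d/2}$ whenever $\mu\ge A_\delta N_j$ and $n$ is large. As $w_\mu\ge\delta$, it follows that
\[
\|w_\mu^{-2}V\|_{d/2}\lesssim1\qquad\text{for }\mu\ge A_\delta N_j .
\]
For these $\mu$, H\"older's inequality, the identity $u_\mu=P_\mu u_{>\mu/4}$ and \eqref{eq:moderate} give
\[
\|w_\mu^{-1}V\nabla_xu_\mu\|_{2_*}\lesssim\|w_\mu\nabla_xu_\mu\|_{2^*}\lesssim\mu\|w_{\mu/4}u_{>\mu/4}\|_{2^*}.
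\]
For $\mu<A_\delta N_j$ we use the trivial bound $\delta^{-1}\mu\|u\|_{2^*}$. In the same way, the first term on the right of \eqref{eq:split} is $\lesssim\|w_\lambda u_{>\lambda}\|_{2^*}$ if $\lambda\ge A_\delta N_j$, and $\lesssim\delta^{-1}\|u\|_{2^*}$ otherwise.

The trivial bounds contribute at most $C_\delta\min(1,N_j/\lambda)\|u(t)\|_{2^*}$ in total. Taking the $L^2_t$ norm and using $\|u\|_{E(J_j)}\lesssim1$, we get
\[
G(\lambda)\lesssim\sum_{\mu\le\lambda}\frac\mu\lambda B(\mu)+C_\delta\Big(\sum_{j=a}^b\min\Big(1,\frac{N_j}\lambda\Big)^2\Big)^{\frac12}.
\]
Since $\min(1,s)^2\le s^{4/3}$ and $\sum N_j^{4/3}\le K^{4/3}$, this proves \eqref{eq:G}.

Now fix $t_0\in J_{j_0}$. Duhamel's formula and Lemma \ref{lem:endpoint} give
\[
B(\mu)\lesssim\|u_{>\mu}(t_0)\|_2+\delta^{\frac2d}G(\mu).
\]
Multiply by $(\mu/\lambda)^{2/3}$, take the supremum over $\mu\le\lambda$, and use \eqref{eq:freq} and \eqref{eq:G}. The result is
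\[
B^*(\lambda)\lesssim\varepsilon(\lambda/N_{j_0})+o(1)+\delta^{\frac2d}B^*(\lambda)+C_\delta(K/\lambda)^{\frac23}.
\]
Fix $\delta$ small enough to absorb the third term. Then $B^*(\lambda)\lesssim\Theta$, where $\Theta$ is the right-hand side in the statement of the lemma.

Since $w_\mu\le1$, the unweighted Strichartz estimate and \eqref{eq:G} give
\[
\|u_{>\mu}\|_S\lesssim\|u_{>\mu}(t_0)\|_2+G(\mu)\lesssim(\lambda/\mu)^{\frac23}\Theta\qquad(\mu\le\lambda).
\]
Hence $Z(\lambda;I_{a,b})\lesssim\sum_{\mu\le\lambda}\frac\mu\lambda\|u_{>\mu}\|_S\lesssim\Theta$.
\end{proof}

\subsection{A truncated Morawetz estimate}
Fix $\lambda$ and put $v=u_{\le\lambda}$. Then
\[
iv_t+Lv=F(v)+\EE,\qquad\EE=P_{\le\lambda}F(u)-F(v).
\]
The next lemma uses the cancellation familiar from Constantin, E and Titi \cite{CET}.

\begin{lem}\label{lem:comm}
For every compact interval $I$ in the lifespan,
\[
\iint_{I\times\R^d}|\EE|\big(|v|+\lambda^{-1}|\nabla_xv|\big)\lesssim Z(\lambda;I)^2 .
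\]
\end{lem}

\begin{proof}
Write $Z=Z(\lambda;I)$ and $g_h(t,x,y)=u(t,x-h,y)-v(t,x,y)$. Splitting $u=u_{>\lambda}+v$, we see that
\[
\|g_h\|_E\lesssim\langle\lambda h\rangle Z,\qquad\|g_h\|_{L^\infty_tL^2_z}\lesssim1 .
\]
Moreover
\[
\EE=\int\varphi_\lambda(h)\big(F(v+g_h)-F(v)\big)\,dh .
\]
By \eqref{eq:lip} we have $\|\EE\|_{E'}\lesssim Z$, which handles the term containing $\nabla_xv$.

For the other term, note that $\int\varphi_\lambda(h)g_h\,dh=0$. We may therefore subtract the real differential $dF(v)g_h$ inside the integral. For all $v,g\in\mathbb C$,
\[
|v|\,|F(v+g)-F(v)-dF(v)g|\lesssim(|v|+|g|)^{\frac4d}|g|^2 .
\]
This is Taylor's formula when $|g|\le|v|/2$, and is immediate otherwise. The claim now follows from \eqref{eq:holder}.
\end{proof}

Write $s=x_1$, and let $d\zeta=dx_2\,dy$ denote integration in the remaining variables. Define
\[
\rho(t,s)=\int|v|^2\,d\zeta,\qquad p(t,s)=2\int\im(\bar v\,\partial_sv)\,d\zeta,
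\]
and
\[
\MM_\lambda(t)=\iint\sgn(s-s')\,p(t,s)\rho(t,s')\,ds\,ds'.
\]

\begin{lem}\label{lem:mor}
If $[t_1,t_2]\subset I$, then
\[
2\int_{t_1}^{t_2}\!\!\int|\partial_s\rho|^2\,ds\,dt\le\MM_\lambda(t_2)-\MM_\lambda(t_1)+C\lambda Z(\lambda;I)^2 .
\]
\end{lem}

\begin{proof}
The operator $L-\partial_s^2$ is self-adjoint in $\zeta$ and commutes with $\partial_s$. It therefore drops out of the marginal conservation laws, which read
\begin{align}
\partial_t\rho+\partial_sp&=e_0,\label{eq:mass}\\
\partial_tp+\partial_s(T-\partial_s^2\rho+Q)&=e_1-\partial_se_2.\notag
\end{align}
Here $T=4\int|\partial_sv|^2\,d\zeta$, $Q=\frac4{d+2}\int|v|^q\,d\zeta$, and
\[
e_0=2\int\im(\bar v\EE)\,d\zeta,\qquad e_1=4\int\re(\EE\,\partial_s\bar v)\,d\zeta,\qquad e_2=2\int\re(\bar v\EE)\,d\zeta .
\]
These identities are justified by mollifying in $y$. Indeed, all $x$-derivatives of $v$ lie in $C_tL^2_z\cap L^q$, and all $x$-derivatives of $P_{\le\lambda}F(u)$ lie in $L^{q'}$.

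Let $H=\sgn*\rho$. Then $\MM_\lambda=\int Hp\,ds$, $\partial_sH=2\rho$ and $\partial_tH=-2p+\sgn*e_0$. Hence
\[
\MM_\lambda'=2\int\big(|\partial_s\rho|^2+\rho T-p^2+\rho Q\big)\,ds+\int\big(p\,(\sgn*e_0)+He_1+2\rho e_2\big)\,ds .
\]
We have $Q\ge0$, and $\rho T\ge p^2$ by the Cauchy--Schwarz inequality. Also $\|H\|_\infty\lesssim1$ and
\[
\|p\|_{L^1_s}+\|\rho\|_{L^\infty_s}\lesssim\|v\|_2\|\partial_sv\|_2\lesssim\lambda .
\]
Integrate in time and apply Lemma \ref{lem:comm}.
\end{proof}

Since $|\MM_\lambda|\lesssim\|\partial_sv\|_2$, \eqref{eq:freq} gives
\begin{equation}\label{eq:Mbound}
|\MM_\lambda(t)|\lesssim\lambda\,\varepsilon(\lambda/N_j)+o(1)\qquad(t\in J_j,\ \lambda\ge N_j).
\end{equation}

\begin{lem}\label{lem:ends}
For all $a\le b$ we have $K_{a,b}\lesssim N_a+N_b$.
\end{lem}

\begin{proof}
Put $K=K_{a,b}$, and take a dyadic $\lambda\in[AK,2AK]$, where $A$ is a large constant.

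Let $t\in J_j$ with $a\le j\le b$. By \eqref{eq:freq} and \eqref{eq:space}, for $A$ and $n$ large, $\rho(t)$ has mass at least $M_c/2$ in an interval of length $O(N_j^{-1})$. Hence $\|\rho(t)\|_\infty\gtrsim N_j$, with a constant independent of $A$. The inequality $\|\rho\|_\infty^3\lesssim\|\rho\|_1\|\partial_s\rho\|_2^2$ and \eqref{eq:scales} now give
\[
\int_{J_j}\int|\partial_s\rho|^2\,ds\,dt\gtrsim N_j .
\]

Sum in $j$, apply Lemmas \ref{lem:mor} and \ref{lem:long} with $j_0=a$ together with \eqref{eq:Mbound}, and let $n\to\infty$. We obtain
\[
K\lesssim\lambda\,\varepsilon(\lambda/N_a)+\lambda\,\varepsilon(\lambda/N_b)+\lambda(K/\lambda)^{\frac43}.
\]
The last term is at most $A^{-1/3}K$. Fix $A$ so large that it can be absorbed. Then $\varepsilon(\lambda/\max(N_a,N_b))\gtrsim A^{-1}$. Since $\varepsilon$ tends to zero, $\lambda/\max(N_a,N_b)$ is bounded by a constant.
\end{proof}

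\subsection{Exclusion of the cascade}

\begin{lem}\label{lem:cascade}
If a concentrating sequence exists, then there is one for which, with some $\vartheta\in(0,1)$,
\begin{equation}\label{eq:geometric}
N_i\lesssim\vartheta^{\,i-j}N_j\qquad(0\le j\le i).
\end{equation}
\end{lem}

\begin{proof}
Suppose that $(N_j)$ is bounded. Lemma \ref{lem:ends} then shows that it is summable over $\Z$. Letting $a\to-\infty$ and $b\to\infty$ in the same lemma shows that its sum is zero, which is absurd.

So $(N_j)$ is unbounded. Replacing $u(t)$ by $\bar u(-t)$ if necessary, we find $a_m\to-\infty$ with $N_{a_m}\ge N_0$. Lemma \ref{lem:ends} gives
\[
\sum_{i=0}^{|a_m|}N_{a_m+i}\lesssim N_{a_m}.
\]

For each $m$, take $u_n$ with $n=n(m)$ sufficiently large. Shift the indices so that $a_m$ becomes $0$, and rescale so that the new $N_0$ equals $1$. The conditions in Definition \ref{def:conc} are countable in number and invariant under these operations. A diagonal extraction therefore gives a concentrating sequence with $\sum_{j\ge0}N_j<\infty$.

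Apply Lemma \ref{lem:ends} to the new sequence and let $b\to\infty$. This gives $\sum_{i\ge j}N_i\lesssim N_j$. So the tails of the series decrease geometrically, and \eqref{eq:geometric} follows.
\end{proof}

\begin{proof}[Concluding the proof of Theorem \ref{thm:main}]
Suppose that the theorem fails. By Proposition \ref{prop:conc} and Lemma \ref{lem:cascade}, there is a concentrating sequence satisfying \eqref{eq:geometric}.

\smallskip
\emph{Step 1: additional regularity, and the sign of $\MM_\lambda$.}
Let $0\le j\le b$. Apply Lemma \ref{lem:long} on $I_{j,b'}$ with $j_0=b'$, where $b'\ge b$ is large. Since $K_{j,b'}\lesssim N_j$ and $N_{b'}\to0$, we get, for every $\lambda$,
\begin{equation}\label{eq:reg}
Z(\lambda;I_{j,b})\lesssim(N_j/\lambda)^{\frac23}+o(1).
\end{equation}
Next apply Lemma \ref{lem:mor} between $t\in I_{0,b}$ and a time in $J_{b'}$, with $b'>b$. By \eqref{eq:Mbound} and \eqref{eq:reg},
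\[
\MM_\lambda(t)\le C\lambda\,\varepsilon(\lambda/N_{b'})+C\lambda^{-\frac13}+o(1).
\]
Taking $b'$ large, we conclude that
\begin{equation}\label{eq:sign}
\MM_\lambda(t)\le C\lambda^{-\frac13}+o(1)\qquad(t\in I_{0,b}).
\end{equation}

\smallskip
\emph{Step 2: a truncated first moment.}
We use large dyadic constants $A_1,A_2$, an index $b$, and a dyadic $\lambda\ge A_1\sup_{j\ge0}N_j$. They will be chosen in this order, and $n$ is chosen last. Put $R=A_2/N_b$.

Let $\chi$ be smooth and even, with $0\le\chi\le1$, $\chi=1$ on $[-1,1]$ and $\chi=0$ outside $[-2,2]$. Define
\[
\Psi(s)=\int_0^{|s|}\chi(s'/R)\,ds',\qquad\omega(s)=\sgn(s)\big(1-\chi(s/R)\big).
\]
Then $\Psi'=\sgn-\omega$ and $\min(|s|,R)\le\Psi(s)\le\min(|s|,2R)$. Set
\[
D(t)=\iint\Psi(s-s')\rho(t,s)\rho(t,s')\,ds\,ds',\qquad\Omega(t)=\int(\omega*\rho)\,p\,ds .
\]
By \eqref{eq:mass},
\[
D'=2\MM_\lambda-2\Omega+O(R\|e_0\|_{L^1_s}).
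\]
Pick $t_0\in J_0$ and $t_1\in J_b$. By \eqref{eq:sign}, Lemma \ref{lem:comm} and \eqref{eq:reg},
\begin{equation}\label{eq:D}
D(t_1)\le D(t_0)+2\int_{I_{0,b}}|\Omega|\,dt+C|I_{0,b}|\lambda^{-\frac13}+CR\lambda^{-\frac43}+o(1).
\end{equation}

\smallskip
\emph{Step 3: the bound for $\Omega$.}
Let $t\in J_j$ with $0\le j\le b$, and put $\phi=\omega*\rho(t)$. By \eqref{eq:geometric} we have $RN_j\gtrsim A_2$. Hence $\|\phi\|_\infty\lesssim1$ and $\|\phi'\|_\infty\lesssim R^{-1}\lesssim N_j$.

Consider the symmetric real bilinear form
\[
\beta(f,g)=\int\phi(x_1)\im\big(\bar f\,\partial_sg+\bar g\,\partial_sf\big)\,dz .
\]
Then $\Omega=\beta(u_{\le\lambda},u_{\le\lambda})$. An integration by parts shows that
\[
|\beta(f,g)|\lesssim\big(\|\partial_sf\|_2+N_j\|f\|_2\big)\|g\|_2 .
\]
Put $\nu=A_1N_j\le\lambda$. Telescoping and using \eqref{eq:reg}, we find
\begin{align*}
|\Omega-\beta(u_{\le\nu},u_{\le\nu})|&\le\sum_{\nu<\mu\le\lambda}|\beta(u_{\le\mu}+u_{\le\mu/2},u_\mu)|\\
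&\lesssim\sum_{\mu>\nu}\mu\Big(\frac{N_j}\mu\Big)^{\frac43}+o(1)\lesssim A_1^{-\frac13}N_j+o(1).
\end{align*}

It remains to bound $|\beta(u_{\le\nu},u_{\le\nu})|\lesssim\nu\|\phi\,u_{\le\nu}\|_2$. For $|s|\le R/2$ we have $|\phi(s)|\le\int_{|s'|\ge R/2}\rho\,ds'$. So \eqref{eq:space}, applied to both $u_{\le\lambda}$ and $u_{\le\nu}$, gives
\[
\|\phi\,u_{\le\nu}\|_2\lesssim\varepsilon(cA_2)+o(1)
\]
for some constant $c>0$. Since $\sum_{j=0}^bN_j|J_j|\lesssim N_b^{-1}$ by \eqref{eq:scales} and \eqref{eq:geometric}, we conclude that
\begin{equation}\label{eq:Omega}
\int_{I_{0,b}}|\Omega|\,dt\lesssim\big(A_1^{-\frac13}+A_1\varepsilon(cA_2)\big)N_b^{-1}+o(1).
\end{equation}

\smallskip
\emph{Step 4: the endpoints.}
At time $t_0$, \eqref{eq:space} gives, for every dyadic $r\ge1$,
\begin{equation}\label{eq:D0}
D(t_0)\lesssim r+R\,\varepsilon(r)^2+o(1).
\end{equation}

At time $t_1$, split $v$ at frequency $r'N_b$, and use Bernstein's inequality in $x_1$ together with \eqref{eq:freq}. For every interval $\ell\subset\R$,
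\[
\int_\ell\rho(t_1,s)\,ds\lesssim|\ell|\,r'N_b+\varepsilon(r')^2+o(1).
\]
Fix $r'$ large and then $c_1\in(0,1)$ small. For large $n$, every interval of length $2c_1/N_b$ then carries mass at most $M_c/4$. For $A_1$ and $n$ large, the total mass of $\rho(t_1)$ is at least $M_c/2$. Since $R\ge c_1/N_b$, it follows that
\begin{equation}\label{eq:D1}
D(t_1)\ge c_2N_b^{-1},\qquad c_2=\tfrac18c_1M_c^2 .
\end{equation}
The constant $c_2$ does not depend on $A_1$, $A_2$, $b$ or $\lambda$.

Insert \eqref{eq:Omega}, \eqref{eq:D0} and \eqref{eq:D1} into \eqref{eq:D}, and multiply by $N_b$. Let $n\to\infty$ and then $\lambda\to\infty$, noting that $|I_{0,b}|\lesssim N_b^{-2}$. We obtain
\[
c_2\lesssim A_1^{-\frac13}+A_1\varepsilon(cA_2)+A_2\,\varepsilon(r)^2+rN_b .
\]
Choosing $A_1$, $A_2$, $r$ and $b$ large, in this order, makes the right-hand side arbitrarily small. This contradiction proves Theorem \ref{thm:main}.
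\end{proof}

\section{Proof of Corollaries \ref{cor:biradial} and \ref{cor:open}}\label{sec:cor}

\begin{proof}[Proof of Corollary \ref{cor:biradial}]
For the sign $+$, apply Theorem \ref{thm:main} with $x$ consisting of two of the coordinates of $z'$. For the sign $-$, the function $\bar u$ solves
\[
i\bar u_t+\Delta_{z''}\bar u-\Delta_{z'}\bar u=|\bar u|^{\frac4d}\bar u,
\]
and we take two of the coordinates of $z''$ instead.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:open}]
The first assertion follows from \eqref{eq:bound} and Lemma \ref{lem:local}(2), (3).

For the second, let $u^h(t,z)=u(t,z+h)$ with $h\in\R^d$. Split $\R$ into $C(\|u_0\|_2)$ intervals on which the $L^q$ norm of $u$, and hence that of $u^h$, is small. On each of them apply \eqref{eq:lip} and the Strichartz estimates to $u^h-u$. This gives
\[
\|u^h-u\|_{L^\infty_tL^2_z}\le C(\|u_0\|_2)\|u_0(\cdot+h)-u_0\|_2 .
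\]
Divide by $|h|$ and let $h\to0$.
\end{proof}

\section{Further remarks}\label{sec:further}

We indicate where each hypothesis was used. Nothing in this section is needed for the proofs.

\medskip
1. \emph{The sign of the nonlinearity.} It enters only through the inequality $Q\ge0$ in Lemma \ref{lem:mor}. For the focusing sign in signature $(d-1,1)$, the only defocusing coordinate direction is transverse to the plane of symmetry. A Morawetz estimate in that direction would require control of the frequency in $y$, which our argument does not provide.

\medskip
2. \emph{The symmetry.} It enters only through Lemma \ref{lem:kernel}. A fixed finite rotation group cannot be expected to play the same role. Data with such a symmetry include widely separated copies of an arbitrary function.

\medskip
3. \emph{The planar equation.} We used $d\ge3$ for the endpoint Strichartz estimate. More seriously, the operator $\partial_1^2-\partial_2^2$ is invariant under no continuous group of rotations. The large data problem for the planar cubic equation, studied in \cite{DMPS}, is therefore not addressed by this method.

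\end{document}
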